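# Graph Searching, Parity Formulas and Monomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We relate the memory needed by algebraic proofs to graph searching with imperfect information. Our main result is that Tseitin formulas on all expanders of bounded degree require linear monomial space in polynomial calculus, over every field. This is optimal and settles an open problem in proof complexity. More generally, for every system of parity equations of bounded arity, monomial space is at least linear in resolution width. The previous general bound was the square root of the width. The central tool turns a refutation that stores $s$ monomials into a strategy for $4s$ cops that catches any number of robbers at once. It also determines the monomial space of Tseitin formulas on 3-edge-connected graphs of bounded degree in characteristic 2, up to a constant factor, and gives new lower bounds for ordering and pebbling formulas.

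## 1 Introduction

Algorithms for satisfiability are limited by memory as well as by time. Proof complexity studies this limitation by asking how much must be stored while a refutation of an unsatisfiable formula is carried out. In resolution one counts clauses. In polynomial calculus with resolution (PCR), which models Gröbner basis computations, one counts monomials [1]. A monomial costs one unit however many variables it contains, and this makes lower bounds on *monomial space* difficult.

A standard test case is the Tseitin formula of a graph, which asks for a set of edges whose degrees have prescribed parities with odd sum. In resolution these formulas are well understood. On an expander with $n$ vertices they need width $\Omega(n)$ [8], and width is a lower bound on clause space [2]. Their width and their variable space are described by games against a visible and an invisible robber, respectively [17].

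Less is known for PCR. Filmus, Lauria, Mikša, Nordström and Vinyals [14] proved a linear space bound for expanders in which every edge is doubled, and the bound $\Omega(\sqrt n)$ for random regular graphs of degree at least 4. Galesi, Kołodziejczyk and Thapen [16] showed that a $c$-CNF refutable in monomial space $s$ has resolution width at most $s^2-s+c$. This gives $\Omega(\sqrt n)$ on all expanders of bounded degree. Austrin and Risse [3] obtained $\Omega(n/\log n)$ when the average degree is a sufficiently large constant. Whether all expanders of bounded degree require linear space has remained open; see [14,16,19]. Similar questions have been asked about ordering principles and pebbling formulas.

Our approach has a parallel in the work of Puchala and Rabinovich [21] on parity games with imperfect information. They represent uncertainty about an opponent by several robbers, so that tree-width and path-width become the two ends of a hierarchy. To catch all robbers at once, they simulate a given strategy but *omit* some of the placements it prescribes. The omissions are stored in memory, and an invariant ensures that they do no harm. Our argument has a similar shape, with a refutation in the role of the given strategy. In [21] the omissions protect monotonicity, whereas here they keep the number of cops small, so we need a different invariant. No theorem of [21] is used.

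A direct simulation would put a cop on every variable of every stored monomial, which is far too expensive. We occupy only some monomials and omit the others, and we consider only assignments on which the omitted monomials vanish. Our main technical result is that the omissions can be chosen so that $4s$ cops suffice, and that the choice does not depend on the robber. The cops' cost is measured by rank in a matroid that we are free to select.

Setting long monomials to zero by a matching argument goes back to the locality lemma of [1], developed further in [15,11,14]. For Tseitin formulas, the argument of [14] works with edge-disjoint cycles whose values can be flipped independently. It therefore cannot give a linear bound on graphs of large girth. We replace disjointness by independence in a matroid and Hall's theorem by Rado's theorem, so the lengths of cycles no longer matter. Closures defined by a rank deficiency have also been used for resolution over parities [12].

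As the main consequence we obtain that a system of parity equations of arity at most $c$ with monomial space $s$ has resolution width at most $12s+3c+3$. This yields the optimal bound $\Theta(n)$ for Tseitin formulas on all expanders of bounded degree, including cubic ones (Section 3). A variant of the simulation improves the bound for ordering principles from $\Omega(\sqrt n)$ [16] to $\Omega(n)$ (Section 4.3). Since the cops never look at the robber, we also get bounds that exceed resolution width, for Tseitin formulas and for pebbling formulas (Section 5). We make no claim about the relation between width and space for arbitrary CNFs, and we do not treat the functional pigeonhole principle, for which a linear bound has also been sought.

## 2 Preliminaries

Graphs are finite and loopless, and undirected unless stated otherwise. For a set $S$ of vertices, $\delta(S)$ is the set of edges with exactly one end in $S$. Throughout, $X$ is a finite set of Boolean variables, and an *assignment* is an element of $\{0,1\}^X$. For a set $C$ of assignments and $T\subseteq X$, we write $C|_T$ for the set of restrictions to $T$. The set of variables of an object is denoted by $\mathrm{var}(\cdot)$.

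### 2.1 Refutations and parity formulas

Fix a field. We consider polynomials in the formal variables $x$ and $\bar x$ for $x\in X$. An assignment $\alpha$ gives $\bar x$ the value $1-\alpha(x)$, and we put $\mathrm{var}(\bar x)=\{x\}$. For a clause $A$, the monomial $m_A$ has a factor $\bar x$ for each literal $x$ of $A$ and a factor $x$ for each literal $\neg x$. Thus $\alpha$ satisfies $A$ if and only if $m_A$ vanishes at $\alpha$.

A *configuration* is a finite set of polynomials. An assignment *satisfies* it if all these polynomials vanish. A *PCR refutation* of a CNF $F$ is a sequence of configurations that starts with the empty one and ends with one containing $1$. Each step does one of the following:

- it *downloads* a clause $A\in F$, that is, adds $m_A$;
- it adds $x^2-x$ or $x+\bar x-1$;
- it adds a linear combination of two stored polynomials, or the product of a stored polynomial and a formal variable;
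- it erases a polynomial.

The *monomial space* of a refutation is the largest number of distinct monomials in one of its configurations. Its minimum over all refutations of $F$ is $\mathrm{MSp}(F)$. All our bounds also hold if monomials are counted with repetitions. The lower bounds use only that steps other than downloads preserve satisfaction, so they hold over every field.

The *resolution width* $W(F)$ is the least $w$ such that $F$ has a resolution refutation whose clauses have at most $w$ literals. We allow weakening. Resolution is then implicationally complete: a clause implied by a set of clauses can be derived from it without using further variables.

A *parity formula of arity $c$* is obtained from a system of linear equations over $\mathrm{GF}(2)$, each with at most $c$ variables. Every equation is replaced by the clauses that exclude its falsifying assignments. Let $G=(V,E)$ be connected and let $\chi:V\to\{0,1\}$ have odd sum. The *Tseitin formula* $\mathrm{Ts}(G,\chi)$ is the parity formula of the unsatisfiable system

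$$\sum_{e\ni v}x_e=\chi(v)\qquad(v\in V).$$

### 2.2 Searching games on matroids

For basic facts on matroids we refer to [20]. Fix a matroid on $X$ with rank function $\mathrm{rk}$ and closure operator $\mathrm{cl}$. A *flat* is a set $T$ with $\mathrm{cl}(T)=T$. We write $\mathrm{rk}(Y\mid T)=\mathrm{rk}(Y\cup T)-\mathrm{rk}(T)$. This is the rank of $Y\setminus T$ in the matroid obtained by contracting $T$.

**Theorem 1.** [22] *Let $Y_1,\dots,Y_p$ be subsets of a matroid such that the union of any $j$ of them has rank at least $j$. Then there are distinct elements $y_i\in Y_i$ that form an independent set.*

A nonempty set $C$ of assignments is *flexible* if, for every flat $T$, every $x\notin T$ and every $\alpha\in C$, some $\gamma\in C$ agrees with $\alpha$ on $T$ and differs from $\alpha$ at $x$.

In the searching game for a CNF $F$, the position of a robber is a flexible set. In each round the cops occupy a flat, the robber moves, and the cops test a clause. The robber may not create new possibilities on the occupied flat, and he is caught unless the tested clause holds on his whole set. The cops do not see him, so their strategy is a fixed sequence.

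Formally, a *search with $k$ cops* is a sequence $(T_1,A_1),\dots,(T_L,A_L)$ of flats $T_i$ of rank at most $k$ and clauses $A_i\in F$. An *escape* is a sequence $C_0,\dots,C_L$ of flexible sets such that, for $1\le i\le L$,

$$C_i|_{T_i}\subseteq C_{i-1}|_{T_i}\qquad\text{and}\qquad\text{every }\alpha\in C_i\text{ satisfies }A_i .$$

A search is *winning* if it has no escape. A winning search therefore catches any number of robbers simultaneously. Section 5 shows how the usual game on a graph arises from this one.

## 3 Parity formulas with bounded monomial space

Theorem 11 below states that a refutation in monomial space $s$ gives a winning search with $4s$ cops, for every matroid on $X$. In this section we construct a matroid in which a robber escapes whenever a parity formula has no narrow refutation.

Fix a system of equations of arity at most $c$ and an integer $q>c$. As in the definition of Gaussian width [6], we add equations as long as they stay short. The *derivable* equations form the smallest set that contains $0=0$ and the given equations, and that contains the sum of two of its members whenever this sum has at most $2q$ variables. In Lemmas 2–4 we assume that $0=1$ is not derivable.

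Let $\mathcal E$ be the set of derivable equations with at least one and at most $q$ variables. Call $Y\subseteq X$ *dependent* if $|Y|>q$ or if $\mathrm{var}(e)\subseteq Y$ for some $e\in\mathcal E$.

**Lemma 2.** *These are the dependent sets of a matroid on $X$.*

*Proof.* The empty set is not dependent, and supersets of dependent sets are dependent. We check circuit elimination. Let $Y_1\ne Y_2$ be minimal dependent sets, let $x\in Y_1\cap Y_2$, and put $Y=(Y_1\cup Y_2)\setminus\{x\}$. If $|Y|>q$, then $Y$ is dependent.

Otherwise $|Y_1\cup Y_2|\le q+1$. Neither of $Y_1,Y_2$ contains the other, so both have at most $q$ elements. By minimality, $Y_i=\mathrm{var}(e_i)$ for some $e_i\in\mathcal E$. The variables of $e_1+e_2$ form a nonempty subset of $Y$. Hence $e_1+e_2\in\mathcal E$ and $Y$ is dependent. □

For a flat $U$ of rank less than $q$, let $C_U$ be the set of assignments that satisfy all $e\in\mathcal E$ with $\mathrm{var}(e)\subseteq U$.

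**Lemma 3.** *Let $B$ be a basis of a flat $U$ of rank less than $q$. Every choice of values on $B\cup(X\setminus U)$ extends to a member of $C_U$. Two members of $C_U$ that agree on $B$ agree on $U$.*

*Proof.* For $x\in U\setminus B$, the set $B\cup\{x\}$ is dependent and has at most $q$ elements. Since $B$ is independent, there is $e_x\in\mathcal E$ with $x\in\mathrm{var}(e_x)\subseteq B\cup\{x\}$. This equation expresses $x$ in terms of $B$. It suffices to show that the equations $e_x$ imply every $e\in\mathcal E$ with $\mathrm{var}(e)\subseteq U$.

Add to $e$, one at a time, the equations $e_x$ with $x\in\mathrm{var}(e)\setminus B$. Every partial sum has its variables in $\mathrm{var}(e)\cup B$, a set of fewer than $2q$ elements, so it is derivable. The final sum has all its variables in $B$. As $B$ is independent, this sum has no variables, and by our assumption it is $0=0$. So $e$ is a sum of equations $e_x$. □

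**Lemma 4.** *Let $U$ and $U'$ be flats of rank less than $q$.*

1. *If $T\subseteq U'$ is a flat, then $C_{U'}|_T\subseteq C_U|_T$.*
2. *The set $C_U$ is flexible.*

*Proof.* Let $T$ be any flat and let $\alpha\in C_{U\cap T}$. Choose a basis $B_0$ of the flat $U\cap T$ and extend it to a basis $B$ of $U$. Choose any values on $B\cup(X\setminus U)$ that agree with $\alpha$ on $B_0\cup(T\setminus U)$. By Lemma 3 they extend to some $\gamma\in C_U$. Both $\alpha$ and $\gamma$ belong to $C_{U\cap T}$ and they agree on $B_0$. By Lemma 3 they agree on $U\cap T$, and hence on $T$.

If $T\subseteq U'$, then $C_{U'}\subseteq C_{U\cap T}$, and (1) follows.

For (2), note that $C_U\neq\emptyset$ by Lemma 3. Let $\alpha\in C_U\subseteq C_{U\cap T}$ and $x\notin T$. If $x\in U$, then $B_0\cup\{x\}$ is independent and we choose $B$ to contain $x$. In either case $x$ lies in $B\cup(X\setminus U)$ and outside $T$. So the construction above lets us choose $\gamma(x)\ne\alpha(x)$. □

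**Theorem 5.** *Every unsatisfiable parity formula $F$ of arity $c$ satisfies, over every field,*

$$W(F)\le 12\,\mathrm{MSp}(F)+3c+3 .$$

*Proof.* Put $s=\mathrm{MSp}(F)$ and $q=4s+c+1$. Suppose that $0=1$ is not derivable. Theorem 11, applied to the matroid of Lemma 2, gives a winning search $(T_i,A_i)_{i\le L}$ with $4s$ cops. Put

$$U_0=\mathrm{cl}(\emptyset),\qquad U_i=\mathrm{cl}(T_i\cup\mathrm{var}(A_i)).$$

These flats have rank at most $4s+c<q$. The equation from which $A_i$ arises belongs to $\mathcal E$ and has its variables in $U_i$. Hence $A_i$ holds on $C_{U_i}$. By Lemma 4, the sequence $C_{U_0},\dots,C_{U_L}$ is an escape, a contradiction.

So $0=1$ is derivable. In a step $e_1+e_2=e_3$ of its derivation, each equation has at most $2q$ variables, and each variable involved occurs in exactly two of the three equations. The step therefore involves at most $3q$ variables. By implicational completeness, the clauses of $e_3$ can be derived from those of $e_1$ and $e_2$ in width $3q$. Thus $W(F)\le 3q$. □

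For a graph $G$ with $n\ge2$ vertices, let $e(G)$ be the minimum of $|\delta(S)|$ over all $S$ with $n/3\le|S|\le 2n/3$.

**Theorem 6.** [8] *If $G$ is connected and $\chi$ has odd sum, then $W(\mathrm{Ts}(G,\chi))\ge e(G)$.*

**Theorem 7.** *Let $G$ be a connected graph with $n$ vertices and maximum degree $\Delta$, and let $\chi$ have odd sum. Over every field,*

$$\mathrm{MSp}(\mathrm{Ts}(G,\chi))\ge\frac{e(G)-3\Delta-3}{12}.$$

*In particular, Tseitin formulas on every family of expanders of bounded degree have monomial space $\Theta(n)$.*

*Proof.* The inequality follows from Theorems 5 and 6, and expanders have $e(G)=\Omega(n)$. For the upper bound, every unsatisfiable CNF with $N$ variables has clause space $N+O(1)$ [13] and hence monomial space $O(N)$ [1]. Here $N\le\Delta n/2$. □

## 4 From $s$ monomials to $4s$ cops

Fix an arbitrary matroid on $X$. For a finite set $J$ of monomials we abbreviate $\mathrm{rk}(\mathrm{var}(J))$ to $\mathrm{rk}(J)$, and similarly for $\mathrm{rk}(J\mid T)$. The monomials *covered* by a flat $T$ form the set

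$$J[T]=\{m\in J:\mathrm{var}(m)\subseteq T\}.$$

A set $O$ of monomials is *$d$-expanding* if $\mathrm{rk}(J)\ge d|J|$ for all $J\subseteq O$.

### 4.1 Omitting placements

The cops' memory will be a set $O$ of monomials that were omitted at some earlier time. We say that a set $C$ of assignments *supports* a configuration $P$ *modulo $O$* if every $\alpha\in C$ at which all monomials of $O$ vanish satisfies $P$.

We first show that a flexible set allows many monomials to be set to zero without disturbing the occupied flat.

**Lemma 8.** *Let $C$ be flexible, $T$ a flat and $N$ a finite set of monomials with $\mathrm{rk}(J\mid T)\ge|J|$ for all $J\subseteq N$. For every $\alpha\in C$ there is $\gamma\in C$ that agrees with $\alpha$ on $T$ and at which all monomials of $N$ vanish.*

*Proof.* Write $N=\{m_1,\dots,m_p\}$. Apply Theorem 1 to the sets $\mathrm{var}(m_j)\setminus T$ in the contraction by $T$. We obtain variables $x_j\in\mathrm{var}(m_j)$ with

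$$x_j\notin\mathrm{cl}(T\cup\{x_1,\dots,x_{j-1}\}).$$

Starting from $\alpha$, treat $j=1,\dots,p$ in turn. One of the two values of $x_j$ makes a factor of $m_j$ zero. By flexibility we can give $x_j$ this value while staying in $C$ and keeping the values on $T\cup\{x_1,\dots,x_{j-1}\}$. □

The next lemma chooses the cops' placement. In it, $M$ is the set of monomials currently stored by the refutation. These have weight $d$, while old omissions have weight 1. The larger weight keeps the memory $d$-expanding. The smaller weight is enough for Lemma 8, and it prevents old omissions from tying up more and more cops.

**Lemma 9.** *Let $M$ and $O$ be finite sets of monomials and let $d\ge1$ be real. There is a flat $T$ with the following properties.*

1. $\mathrm{rk}(T)\le d|M|+|O[T]|$.
2. *If $J\subseteq M\cup O$ and $J[T]=\emptyset$, then $\mathrm{rk}(J\mid T)\ge d|J\cap M|+|J\cap O|$.*
3. *If $Q\subseteq O$ is $d$-expanding, then so is $Q[T]\cup(M\setminus M[T])$.*

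*Proof.* Choose a flat $T$ that maximizes

$$g(T)=d\,|M[T]|+|O[T]|-\mathrm{rk}(T).$$

Since $g(T)\ge g(\mathrm{cl}(\emptyset))\ge0$, we have (1).

For $J$ as in (2), put $T'=\mathrm{cl}(T\cup\mathrm{var}(J))$. This flat covers $J$ and everything that $T$ covers. Hence

$$0\ge g(T')-g(T)\ge d|J\cap M|+|J\cap O|-\mathrm{rk}(J\mid T).$$

For (3), let $J_1\subseteq Q[T]$ and $J_2\subseteq M\setminus M[T]$. As $\mathrm{var}(J_1)\subseteq T$, submodularity of the rank and (2) give

$$\mathrm{rk}(J_1\cup J_2)\ge\mathrm{rk}(J_1)+\mathrm{rk}(J_2\mid T)\ge d|J_1|+d|J_2|.\qquad\square$$

After moving to $T$, the cops record the stored monomials that $T$ does not cover. Of the old omissions, they need to retain only the covered ones.

**Lemma 10.** *Let $P$ be a configuration with set of monomials $M$. Let $T$ be given by Lemma 9 for $M$, $O$ and $d$, and put*

$$O'=O[T]\cup(M\setminus M[T]).$$

*If a flexible set $C$ supports $P$ modulo $O$, and $C'|_T\subseteq C|_T$, then $C'$ supports $P$ modulo $O'$.*

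*Proof.* Let $\alpha'\in C'$ be such that all monomials of $O'$ vanish at $\alpha'$. Some $\alpha\in C$ agrees with $\alpha'$ on $T$. Let $N$ consist of the monomials of $M\cup O$ that $T$ does not cover. By Lemma 9(2) and Lemma 8, there is $\gamma\in C$ that agrees with $\alpha'$ on $T$ and at which all monomials of $N$ vanish.

The monomials of $O[T]$ vanish at $\alpha'$, and hence at $\gamma$. The other monomials of $O$ belong to $N$. So all monomials of $O$ vanish at $\gamma$, and $\gamma$ satisfies $P$.

A monomial of $M[T]$ has the same value at $\alpha'$ and $\gamma$, because they agree on $T$. A monomial of $M\setminus M[T]$ vanishes at both. Hence every polynomial of $P$ has the same value at $\alpha'$ and $\gamma$, and $\alpha'$ satisfies $P$. □

### 4.2 One search for all robbers

We can now prove the main technical result.

**Theorem 11.** *Suppose that $F$ has a PCR refutation in monomial space $s$ that downloads the clauses $A_1,\dots,A_L$ in this order. Then, for every matroid on $X$, there is a winning search $(T_1,A_1),\dots,(T_L,A_L)$ with $4s$ cops.*

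*Proof.* For $1\le i\le L$, let $P_i$ be the configuration just before the $i$-th download, and let $M_i$ be its set of monomials. Let $P_{L+1}$ be the final configuration. Every assignment satisfies $P_1$, and every assignment that satisfies $P_i$ and $A_i$ satisfies $P_{i+1}$.

Put $O_0=\emptyset$. For $i\ge1$, let $T_i$ be given by Lemma 9 for $M_i$, $O_{i-1}$ and $d=2$, and put

$$O_i=O_{i-1}[T_i]\cup(M_i\setminus M_i[T_i]).$$

These definitions do not refer to a robber. We prove three invariants.

**(Omit)** The set $O_i$ is 2-expanding.

**(Cops)** For $i\ge1$, $\mathrm{rk}(T_i)\le4s$.

**(Robs)** For every escape $C_0,\dots,C_L$, the set $C_i$ supports $P_{i+1}$ modulo $O_i$.

They hold for $i=0$. Assume that they hold for $i-1$.

**The cops' move.** (Omit) follows from Lemma 9(3). Since $O_{i-1}$ is 2-expanding, $|O_{i-1}[T_i]|\le\mathrm{rk}(T_i)/2$. So Lemma 9(1) gives

$$\mathrm{rk}(T_i)\le2s+\mathrm{rk}(T_i)/2,$$

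which is (Cops).

**The robbers' move.** The flexible set $C_{i-1}$ supports $P_i$ modulo $O_{i-1}$, and $C_i|_{T_i}\subseteq C_{i-1}|_{T_i}$. By Lemma 10, $C_i$ supports $P_i$ modulo $O_i$. As $A_i$ holds on $C_i$, we obtain (Robs).

**The end of the search.** Suppose that there is an escape. By (Omit) and Lemma 8 with $T=\mathrm{cl}(\emptyset)$, all monomials of $O_L$ vanish at some $\gamma\in C_L$. By (Robs), $\gamma$ satisfies $P_{L+1}$. This is impossible, since $1\in P_{L+1}$. □

### 4.3 Omitting clauses of the formula

If the clauses that threaten a robber expand in the matroid, they can be put into the memory as well. The robber then need not move at all.

**Theorem 12.** *Let $F$ be unsatisfiable and let $C$ be flexible. Call a clause of $F$ critical if it fails at some member of $C$. Let $0<\varepsilon\le1$ and let $q\ge1$ be an integer. If every set $J$ of at most $q$ critical clauses satisfies $\mathrm{rk}(\mathrm{var}(J))\ge(1+\varepsilon)|J|$, then*

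$$\mathrm{MSp}(F)>\varepsilon^2(q-1)/16 .$$

*Proof.* Suppose there is a refutation in monomial space $s\le\varepsilon^2(q-1)/16$, and put $d=4/\varepsilon$. We maintain a set $O=Q\cup H$, initially empty, such that

- $Q$ is $d$-expanding;
- $H$ consists of at most $q$ monomials $m_A$ of critical clauses;
- $C$ supports the current configuration modulo $O$.

The first two conditions imply, for every $J\subseteq O$,

$$|J|\le|J\cap Q|+|J\cap H|\le\Bigl(\frac\varepsilon4+\frac1{1+\varepsilon}\Bigr)\mathrm{rk}(J)\le\Bigl(1-\frac\varepsilon4\Bigr)\mathrm{rk}(J).\tag{$*$}$$

Only downloads require an update. Before a clause $A$ is downloaded, apply Lemma 9 to $O$, $d$ and the set $M$ of stored monomials. By Lemma 9(1) and $(*)$,

$$\mathrm{rk}(T)\le4s/\varepsilon+(1-\varepsilon/4)\,\mathrm{rk}(T).$$

Thus $|H[T]|\le\mathrm{rk}(T)\le16s/\varepsilon^2\le q-1$. Replace $Q$ by $Q[T]\cup(M\setminus M[T])$ and $H$ by $H[T]$. By Lemma 9(3) and Lemma 10 with $C'=C$, the three conditions still hold. If $A$ is critical, add $m_A$ to $H$. Then the conditions hold after the download as well.

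At the end, $(*)$ and Lemma 8 give a member of $C$ at which all monomials of $O$ vanish. It satisfies the final configuration, a contradiction. □

In the free matroid, with $C=\{0,1\}^X$, the hypothesis is ordinary expansion of clauses into variables. The known bounds for random CNFs [11,9] use an expansion factor close to 2 or larger. Theorem 12 allows any constant factor above 1.

A different matroid handles the *ordering principle* $\mathrm{OP}(G)$ of a graph $G=(V,E)$. This formula has a variable $x_{uv}$ for every ordered pair of distinct vertices. Its clauses state that these variables describe a strict linear order and that, for each $v$, some neighbour $u$ of $v$ satisfies $x_{uv}$.

**Corollary 13.** *If every set $S$ of at most $q$ vertices of $G$ has at least $2|S|$ neighbours outside $S$, then $\mathrm{MSp}(\mathrm{OP}(G))>(q-1)/16$. In particular, the monomial space is $\Omega(n)$ for the complete graph and for suitable expanders of bounded degree on $n$ vertices.*

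*Proof.* Regard $x_{uv}$ as an edge joining $u$ and $v$, and take the cycle matroid of the resulting multigraph. A flat consists of all variables inside the classes of some partition of $V$. Let $C$ be the set of linear orders. If $u$ and $v$ lie in different classes, we can list the classes one after another, keep the order within each class, and put the class of $u$ before or after that of $v$. So $C$ is flexible.

Only the clauses that ask for a smaller neighbour are critical. Consider these clauses for a set $S$ of at most $q$ vertices. For each neighbour $u\notin S$ of $S$, choose one variable $x_{uv}$ occurring in them. The chosen variables form a forest with at least $2|S|$ edges. So Theorem 12 applies with $\varepsilon=1$. For the complete graph we can take $q=\lfloor n/3\rfloor$. □

## 5 Many robbers and path-width

So far we have followed a single robber. We now follow the set of all surviving robbers, as in the powerset construction considered in [21]. This gives lower bounds even for formulas of constant width.

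The *cut-width* $\mathrm{cw}(G)$ is the least $k$ for which the vertices can be ordered so that every initial segment $S$ satisfies $|\delta(S)|\le k$. On graphs of bounded degree it is within a constant factor of the path-width. The next lemma is the monotonicity argument of Bienstock and Seymour [10], which we include in the form needed here.

**Lemma 14.** *Let $\emptyset=S_0,S_1,\dots,S_L=V$ satisfy $|S_i\setminus S_{i-1}|\le1$ and $|\delta(S_i)|\le k$ for all $i\ge1$. Then $\mathrm{cw}(G)\le k$.*

*Proof.* Among all such sequences of length $L$, choose one that minimizes $\sum_i|\delta(S_i)|$ and, subject to this, $\sum_i|S_i|$. Let $1<i<L$. Replacing $S_i$ by $S_{i-1}\cup S_i$ preserves the condition on differences, so minimality gives $|\delta(S_{i-1}\cup S_i)|\ge|\delta(S_i)|$. By submodularity, $|\delta(S_{i-1}\cap S_i)|\le|\delta(S_{i-1})|$.

Replacing $S_{i-1}$ by $S_{i-1}\cap S_i$ also preserves the condition on differences. By minimality, $S_{i-1}\subseteq S_i$. The sequence is therefore increasing, and it defines the required order. □

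**Theorem 15.** *Let $G$ be 3-edge-connected with maximum degree $\Delta$, and let $\chi$ have odd sum. Over every field,*

$$\mathrm{MSp}(\mathrm{Ts}(G,\chi))\ge(\mathrm{cw}(G)-\Delta)/12 .$$

*In characteristic 2, also $\mathrm{MSp}(\mathrm{Ts}(G,\chi))\le2\,\mathrm{cw}(G)+O_\Delta(1)$.*

*Proof.* Identify variables with edges and take the bond matroid of $G$. If $G-T$ has $p$ components, then $\mathrm{rk}(T)=|T|-p+1$. The flats are the sets $T$ for which $G-T$ has no bridge. If $p\ge2$, then at least three edges of $T$ leave each component, so $p\le2|T|/3$. In all cases, $|T|\le3\,\mathrm{rk}(T)$.

For a vertex $u$, let $C_u$ be the set of assignments that violate the equation of $u$ and no other. It is nonempty, since $G$ is connected and $\chi$ has odd sum. An edge outside a flat $T$ lies on a cycle of $G-T$, and flipping the values along a cycle preserves $C_u$. So $C_u$ is flexible. Flipping the values along a path from $u$ to $u'$ maps $C_u$ onto $C_{u'}$. Hence $C_u|_T=C_{u'}|_T$ whenever $u$ and $u'$ are connected in $G-T$.

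Let $s=\mathrm{MSp}(\mathrm{Ts}(G,\chi))$ and take the winning search $(T_i,A_i)_{i\le L}$ of Theorem 11. Let $v_i$ be a vertex whose equation gives rise to $A_i$. Define

$$R_0=V,\qquad R_i=\mathrm{Reach}_{G-T_i}(R_{i-1})\setminus\{v_i\},$$

where $\mathrm{Reach}_{G-T}(R)$ is the union of the components of $G-T$ that meet $R$.

If $R_L\ne\emptyset$, we can trace back vertices $u_i\in R_i$ such that $u_{i-1}$ and $u_i$ are connected in $G-T_i$. Since $u_i\ne v_i$, the sets $C_{u_i}$ would form an escape. So $R_L=\emptyset$. Moreover, $R_{i-1}\setminus R_i\subseteq\{v_i\}$ and

$$|\delta(R_i)|\le|T_i|+\Delta\le12s+\Delta .$$

Lemma 14, applied to the sets $V\setminus R_i$, gives the lower bound.

For the upper bound, go through an optimal order of the vertices. For the current initial segment $S$, store the polynomial

$$p_S=\sum_{e\in\delta(S)}x_e+\sum_{v\in S}\chi(v).$$

In characteristic 2, the polynomial $p_{\{v\}}$ vanishes on all assignments that satisfy the clauses of $v$. It can therefore be derived from them, in space depending only on $\Delta$. For the next vertex $v$, form $p_{S\cup\{v\}}=p_S+p_{\{v\}}$ and erase everything else. The process ends with $p_V=1$. □

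Some connectivity assumption is necessary. Binary trees have unbounded cut-width, but their Tseitin formulas are refuted by unit propagation and hence in constant space. On the other hand, cubic Halin graphs over balanced trees are 3-edge-connected and have tree-width 3 and cut-width $\Omega(\log n)$. Their Tseitin formulas have constant resolution width [17], yet they need monomial space $\Omega(\log n)$.

The same argument applies when the robbers are assignments to another formula. For a CNF $F$, let $F[\oplus]$ arise by substituting $z'\oplus z''$ for each variable $z$ and expanding each clause into an equivalent set of clauses. The *variable space* of a resolution refutation is the largest number of distinct variables in the clauses stored at one time. Ben-Sasson and Nordström [7] obtained refutations of $F$ with small variable space by projecting refutations of $F[\oplus]$ with small clause space. For monomial space, the projection in [4] loses a factor logarithmic in the size of the refutation, and [14] bounds only the width of $F$.

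**Theorem 16.** *Let $F$ be a $c$-CNF. If $F[\oplus]$ has a PCR refutation in monomial space $s$ with $L$ downloads, then $F$ has a resolution refutation in variable space at most $4s+c$ with at most $L$ downloads.*

*Proof.* Let the rank of a set of variables be the number of pairs $\{z',z''\}$ it meets. The flats are the unions of pairs. For an assignment $\zeta$ to the variables of $F$, let $C_\zeta$ consist of all $\alpha$ with $\alpha(z')\oplus\alpha(z'')=\zeta(z)$ for every $z$. This set is flexible, because we can flip both variables of a pair.

Take the winning search $(T_i,A_i)_{i\le L}$ of Theorem 11. Let $Z_i$ be the set of variables of $F$ whose pairs lie in $T_i$, and let $B_i\in F$ be a clause from which $A_i$ arises. Let $R_0$ be the set of all assignments to the variables of $F$, and put

$$R_i=\{\zeta:\ \zeta|_{Z_i}\in R_{i-1}|_{Z_i}\text{ and }\zeta\text{ satisfies }B_i\}.$$

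A member of $R_L$ could be traced back to an escape $C_{\zeta_0},\dots,C_{\zeta_L}$. Hence $R_L=\emptyset$.

Put $Y_0=\emptyset$ and $Y_i=Z_i\cup\mathrm{var}(B_i)$. Then $|Y_i|\le4s+c$, and membership in $R_i$ depends only on the values on $Y_i$. Let $D_i$ be the set of all non-tautological clauses over $Y_i$ that hold on $R_i$. The clauses of $D_{i-1}$ whose variables lie in $Z_i$ express exactly the condition $\zeta|_{Z_i}\in R_{i-1}|_{Z_i}$.

To pass from $D_{i-1}$ to $D_i$, keep only these clauses and download $B_i$. By implicational completeness, we can then derive $D_i$ using only variables of $Y_i$. Finally, $D_0=\emptyset$ and $D_L$ contains the empty clause. □

Consider a directed acyclic graph with one sink and in-degree at most 2. Its *pebbling formula* is the 3-CNF stating that the sources are true, that a vertex is true if all its predecessors are, and that the sink is false.

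**Corollary 17.** *There are pebbling formulas $F_n$ such that the 6-CNFs $F_n[\oplus]$ have $O(n)$ clauses and resolution refutations of length $O(n)$ and width $O(1)$, but need monomial space $\Omega(n/\log n)$ over every field.*

*Proof.* Every resolution refutation of a pebbling formula has variable space at least the black-white pebbling number of its graph [5]. There are such graphs with $O(n)$ vertices and black-white pebbling number $\Omega(n/\log n)$ [18]. Theorem 16 gives the lower bound. For the short refutation, derive the two clauses expressing $z'\oplus z''=1$ for each vertex $z$ in topological order. Each vertex takes a constant number of steps on at most six variables, and the clauses derived for the sink contradict its axioms. □
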